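\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
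\newtheorem{Def}[The]{Definition}
\theoremstyle{definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Ballistic relaxation of velocity-jump and event-chain samplers
for hard spheres and dilute fluids.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $N$ hard spheres, or $N$ particles with a smooth non-negative pair potential of finite range, at a fixed small density in a periodic box of side $L$, in dimension $d\geqslant2$. We prove that three kinetic samplers, refreshed at rate $1/L$, relax ballistically: i) event-chain Monte Carlo; ii) hard-sphere molecular dynamics; iii) the velocity-jump processes of Monmarch\'e, Rousset and Zitt, factorized over pairs, uniformly in their time step. From any polynomially warm start, the unlabelled configuration reaches equilibrium in total variation within a time that corresponds to $NL^{1+o(1)}$ collisions. The local Metropolis algorithm needs at least of order $NL^2$ steps. For hard disks, this is $N^{3/2+o(1)}$ against $N^2$. These targets are far from log-concave. The proof rests on a Poincar\'e--Lions inequality with the optimal power of $L$, in which the conservation of momentum and the indistinguishability of the particles take the place of convexity.
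\end{abstract}

\tableofcontents

\section{Introduction}

The two oldest methods of molecular simulation were devised for the same model. Metropolis et al.~\cite{Metro} displace one hard disk at a time by a small random step, while Alder and Wainwright \cite{AW} let all the particles fly and collide. Velocity-jump processes keep the inertia of the second method and the exactness of the first. They include event-chain Monte Carlo \cite{BKW,MKK}, the sampler of Peters and de With \cite{PdW}, and the family of Monmarch\'e, Rousset and Zitt \cite{MRZ}, which connects the latter to the Hamiltonian dynamics through a time step $\eps$ and has the right equilibrium for every $\eps$. The main reason for using such processes is that they are expected to be ballistic. For a fluid in a box of side $L$ this has a precise meaning: equilibrium should be restored after about $L$ operations per particle, where a reversible local algorithm needs $L^2$.

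\bigskip

The available theory does not give this. The $L^2$ method of \cite{DMS}, applied to velocity-jump processes in \cite{ADNR,MRZ}, yields rates that are no better than the spectral gap of the reversible diffusion. A square-root improvement was obtained by Cao, Lu and Wang \cite{CLW,LW}, building on \cite{AAMN}. It has been extended to general lifts and to domains with boundary \cite{EL1,EL2}, to relative entropy (see \cite{MW} and references therein) and to mean-field models \cite{Mon}. In these works the potential has to be convex, up to an error of the order of the spectral gap, and so does the domain. For a fluid, the gap is at most of order $L^{-2}$, while a single interacting pair can give the Hessian a negative eigenvalue of order one. The resulting bounds on the relaxation time are at best of order $L^2$. For hard spheres, the configuration space is the complement of a union of cylinders. Speed-ups of event chains have been established for particles on a line \cite{KK,LK,EGHLM}, where ordering the particles restores convexity. For hard spheres in dimension two or more, the results we know of concern invariance and ergodicity \cite{MGM}.

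\bigskip

We prove ballistic relaxation in the thermodynamic limit, in every dimension $d\geqslant2$, at all densities below a constant that depends only on $d$. The result covers the processes of \cite{MRZ} for all $\eps\in[0,\infty]$, provided they are factorized over pairs, as well as hard-sphere molecular dynamics and event chains. To our knowledge, it is the first proof that event-chain Monte Carlo beats the Metropolis algorithm by a power of $N$ for hard disks, the system for which it was introduced.

The statement has three limitations. The initial law must be polynomially warm, the labels of the particles are ignored, and a factor $L^{o(1)}$ is lost. We also stress that it compares local dynamics. At these densities, a chain that may relocate a particle anywhere in the box mixes in $O(N\log N)$ steps \cite{KMM,HM}.

\bigskip

The proof reduces the question to a static inequality of Poincar\'e--Lions type, which is established by separating two scales. We blur each particle by a noise whose range is a power of $\log L$. The blurred particles interact through a weak potential of long range. By translation invariance, the Hessian of this potential only sees differences between the displacements of nearby particles. For symmetric observables such a difference is odd under the exchange of the two particles, so that it is controlled by its gradient. The negative term in Bochner's formula can then be absorbed by the positive one. Below the scale of the noise, losses of order $L^{o(1)}$ are harmless, and rare dense clusters can be treated by geometric arguments. Two-scale decompositions and conditioning on a noisy copy are familiar in the study of log-Sobolev inequalities, see \cite{GOVW,BB}.

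\bigskip

Section~\ref{sec:setting} describes the samplers and states the main result, Theorem~\ref{th:main}, together with lower bounds. In Section~\ref{sec:hypo} it is deduced from the Poincar\'e--Lions inequality, Theorem~\ref{th:lions}. The large and the small scales in this inequality are the subject of Sections~\ref{sec:large} and~\ref{sec:small}. A lemma on the divergence equation and the proof of the lower bounds are deferred to Section~\ref{sec:supp}.

\section{Kinetic samplers for particle systems}\label{sec:setting}

\subsection{General setting}

Let $d\geqslant 2$ and $\T=(\R/L\mathbb Z)^d$. The target measure on $\T^N$ is
\[
\nu(\dd x)\propto e^{-U(x)}\dd x,\qquad U(x)=\sum_{i<j}W(x_i-x_j),
\]
where the pair potential is of one of two kinds.
\begin{itemize}
\item \emph{Soft particles}: $W$ is smooth, even, non-negative, and vanishes outside the unit ball.
\item \emph{Hard spheres}: $W=+\infty$ on the closed unit ball and $W=0$ elsewhere.
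\end{itemize}
Set $\Omega=\{U<\infty\}$. The velocity $v\in(\R^d)^N$ has a centered law $\gamma$ with covariance $\sigma^2 I$. We write $\pi=\nu\otimes\gamma$ and $\Pi f(x)=\int f(x,v)\gamma(\dd v)$. For soft particles the generator is
\[
\cL=v\cdot\na_x+\sum_{i<j}\cF_{ij}+\eta(\Pi-I),
\]
where $\eta>0$ is the refreshment rate and $\cF_{ij}$ accounts for the field
\[
\xi_{ij}(x)=\na_x\big(W(x_i-x_j)\big)\in(\R^d)^N .
\]
For hard spheres, $\cF_{ij}$ is replaced by a rule applied when $i$ and $j$ come into contact.

\subsection{Two families of samplers}

\paragraph{Gaussian samplers}
Here $\gamma$ is the standard Gaussian law and $\sigma=1$. Let $T=\xi_{ij}/|\xi_{ij}|$ and let $G$ be a standard real Gaussian variable. For $\eps\in(0,\infty)$, the jump operator of \cite[Section 3.3]{MRZ} is
\[
\cF_{ij}\varphi(v)=\frac{|\xi_{ij}|}{\eps}\,\E\Big[(\eps v\cdot T+G)_+\Big(\varphi\Big(v-\frac{2\eps}{1+\eps^2}(\eps v\cdot T+G)T\Big)-\varphi(v)\Big)\Big].
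\]
We include the two limits. For $\eps=0$, $\cF_{ij}=-\xi_{ij}\cdot\na_v$, which gives randomized Hamiltonian Monte Carlo. For $\eps=\infty$, $v$ jumps to $v-2(v\cdot T)T$ at rate $(v\cdot\xi_{ij})_+$, as in \cite{PdW}. For hard spheres the collisions are elastic.

\paragraph{Event chains}
Here $\gamma$ is uniform on the $2dN$ signed coordinate vectors and $\sigma^2=1/(dN)$. A single particle moves, at unit speed along an axis. The velocities $v_i$ and $v_j$ are exchanged at rate $(v\cdot \xi_{ij})_+$ for soft particles \cite{MKK}, and at contact for hard spheres \cite{BKW}. The chains have exponential lengths with mean $1/\eta$.

\bigskip

Let $(P_t)$ be the semigroup of one of these processes and let $\cR f(x,v)=f(x,-v)$. We denote by $\|\cdot\|$ and $\br{\cdot,\cdot}$ the norm and the scalar product of $L^2$, with the Hilbert--Schmidt norm for matrices, and we set $f^\perp=f-\Pi f$. We use the following standard facts. The process is defined for all times from $\pi$-almost every point, it preserves $\pi$, and
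\begin{equation}\label{eq:facts}
P_t^*=\cR P_t\cR,\qquad \|P_tf\|^2+2\eta\int_0^t\|(P_sf)^\perp\|^2\dd s\leqslant\|f\|^2 .
\end{equation}
Let us recall why. The jump kernel $q$ and its total rate $\lambda$ satisfy
\[
\gamma(\dd v)q(x,v;\dd v')=\gamma(\dd v')q(x,-v';-\dd v),\qquad \lambda(x,v)-\lambda(x,-v)=v\cdot\na U(x).
\]
Hence the density of a path started from $\pi$ is unchanged when time and velocities are reversed (see \cite{AL} for this symmetry), and $\pi(\lambda)<\infty$ excludes explosion. For hard spheres, both collision rules preserve the flux of $\pi$ through the boundary, which is finite, and the usual construction of billiard flows \cite{Alex} applies; see also \cite{MGM}. The inequality in \eqref{eq:facts} holds because $\cL-\eta(\Pi-I)$ generates a contraction semigroup.

\subsection{Main result}

A function is called \emph{symmetric} if it is invariant under relabelling of the particles.

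\begin{The}[Ballistic relaxation]\label{th:main}
For each $d\geqslant2$ there exists $\rho>0$ with the following property. Given $W$ and $A>0$, there is a function $K=K(L)=L^{o(1)}$ such that, for $L$ large enough and $N\leqslant\rho L^d$, all the samplers above satisfy
\[
\|P_tf\|^2\leqslant 2e^{-t/\tau}\|f\|^2+L^{-A}\|f\|_\infty^2,\qquad \tau=\frac{K}{\sigma^2}\Big(\frac1\eta+\eta L^2\Big),
\]
for all $t\geqslant0$, $\eta>0$, $\eps\in[0,\infty]$ and all bounded symmetric $f$ with $\pi f=0$.
\end{The}

\begin{Cor}[Mixing from a warm start]
Let $\eta=1/L$ and suppose that the initial law has density at most $L^A$ with respect to $\pi$. The law of the unlabelled system is within $L^{-A}$ of equilibrium in total variation after a time $L^{1+o(1)}$ for Gaussian samplers, and $NL^{1+o(1)}$ for event chains.
\end{Cor}

\begin{proof}
The symmetrized density $h$ evolves according to $\cR P_t\cR$. Apply Theorem~\ref{th:main}, with the exponent $5A$, to $\cR(h-1)$ at time $6A\tau\log L$.
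\end{proof}

\begin{Rem}[Number of collisions]
Under $\nu$ the joint density of two particles is at most $4L^{-2d}$, see \eqref{eq:dom}. At equilibrium, the mean number of jumps or collisions per unit time is therefore $O(1)$ for event chains, $O(N)$ for elastic spheres and $O((1+1/\eps)N)$ for the processes of \cite{MRZ}. At fixed $\eps>0$, each of the times above thus corresponds to $NL^{1+o(1)}$ events.
\end{Rem}

The next result shows that the power of $L$ is the right one, and that it is out of reach of the local Metropolis algorithm.

\begin{Pro}[Lower bounds]\label{pr:lower}
Let $N\leqslant\rho L^d$ and $\phi(x)=\sum_i\cos(2\pi x_i^1/L)$. There is $c=c(d)>0$ such that $\Var_\nu(\phi)\geqslant cN$ and the stationary autocorrelation of $\phi$ is at least $1/2$:
\begin{enumerate}[label=(\alph*)]
\item up to time $c\,\eta L^2/\sigma^2$, for the samplers above;
\item up to time $cL$, for any stationary process with $\dot X_t=V_t$, positions of law $\nu$ and independent standard Gaussian velocities;
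\item up to $cNL^2$ steps, for any $\nu$-reversible chain that moves one particle at a time, by a distance at most one.
\end{enumerate}
\end{Pro}

\begin{Rem}[On the restrictions]
A tagged particle is expected to diffuse, so that symmetry should be necessary. The term $L^{-A}\|f\|_\infty^2$, of the kind found in weak Poincar\'e inequalities \cite{RW}, discards rare configurations. Stable packings of hard disks exist at arbitrarily low density \cite{Kahle}, and we make no claim about a true spectral gap.
\end{Rem}

\section{Hypocoercivity}\label{sec:hypo}

For a vector field $F=(F_1,\dots,F_N)$, write $\na^*F=-\dv F+\na U\cdot F$ on $\Omega$.

\begin{Def}
A field $F:\T^N\to(\R^d)^N$ is \emph{admissible} if it is Lipschitz and, in the case of hard spheres, $F_i(x)=F_j(x)$ whenever $x\in\overline\Omega$ and $|x_i-x_j|=1$. We set
\[
\|F\|_*^2=L^{-2}\|F\|^2+\|\na F\|^2+\sum_i\Big\|\sum_j\one_{|x_i-x_j|<1}|F_i-F_j|\Big\|^2
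\]
and, for $f\in L^2(\nu)$,
\[
[f]=\sup\big\{\br{f,\na^*F}\ :\ F\text{ admissible},\ \|F\|_*\leqslant1\big\}.
\]
\end{Def}

Thus $[f]$ is an $H^{-1}$ norm of $\na f$. The core of the paper is the following statement.

\begin{The}[Poincar\'e--Lions inequality]\label{th:lions}
In the setting of Theorem~\ref{th:main}, every bounded symmetric function $f$ on $\Omega$ with $\nu f=0$ satisfies
\[
\|f\|^2\leqslant K[f]^2+L^{-A}\|f\|_\infty^2 .
\]
\end{The}

In \cite{CLW,EL2}, convergence rates come from space-time inequalities of this type. We use velocity reversal to do with the static one. For related links between relaxation and singular values of the generator, see \cite{Chat,EL3}.

\begin{Lem}\label{le:test}
Let $F$ be admissible and $\psi=v\cdot F$. Then $\psi$ is in the domain of $\cL$ and
\[
\cL\psi=-\sigma^2\na^*F+r,\qquad \Pi r=0,\qquad \|r\|\leqslant C_W\,\sigma(1+\eta L)\|F\|_*,
\]
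where $C_W$ depends only on $d$ and $W$.
\end{Lem}

\begin{proof}
Hard collisions conserve $v_i+v_j$, hence $\psi$. By Dynkin's formula, $\psi$ is in the domain and
\[
\cL\psi=v\cdot(\na F)v-\eta\psi+\sum_{i<j}\cF_{ij}\psi ,
\]
the sum being absent for hard spheres. Under $\gamma$, the first term has mean $\sigma^2\dv F$ and variance at most $2\sigma^2|\na F|^2$. The second is centered, with variance $\eta^2\sigma^2|F|^2$.

For Gaussian samplers,
\[
\cF_{ij}\psi=-(\xi_{ij}\cdot F)\,h_\eps(v\cdot T),\qquad h_\eps(s)=\frac{2}{1+\eps^2}\E(\eps s+G)_+^2 ,
\]
with $h_0=1$ and $h_\infty(s)=2s_+^2$. For every $\eps$, $h_\eps(v\cdot T)$ has mean $1$ and second moment at most $6$. Terms attached to disjoint pairs are independent, and $|\xi_{ij}\cdot F|\leqslant\|\na W\|_\infty|F_i-F_j|$.

For event chains, $\cF_{ij}\psi=-(v\cdot\xi_{ij})_+(v_i-v_j)\cdot(F_i-F_j)$. This has mean $-\sigma^2\xi_{ij}\cdot F$ and vanishes unless $i$ or $j$ moves. Each particle moves with probability $d\sigma^2$.

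In both cases the sum has mean $-\sigma^2\na U\cdot F$ and variance at most a constant times $\sigma^2\sum_i(\sum_j\one_{|x_i-x_j|<1}|F_i-F_j|)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $t_0=1/\eta$, $f_t=P_tf$, $a(t)=6t(t_0-t)/t_0^3$ and
\[
\tilde f=\int_0^{t_0}a(t)f_t\,\dd t,\qquad \delta^2=\frac1{t_0}\int_0^{t_0}\|f_t^\perp\|^2\dd t\leqslant\frac12\big(\|f\|^2-\|f_{t_0}\|^2\big).
\]
We first check that little is lost by averaging in time. By \eqref{eq:facts}, $\br{\cR f_s,f_t}=\br{\cR f,f_{s+t}}$ depends only on $u=(s+t)/2$. For $s,t\leqslant t_0$ we get
\[
\br{\cR f_s,f_t}=\br{\cR f_u,f_u}\geqslant\|f_{t_0}\|^2-2\|f_u^\perp\|^2 .
\]
If $s$ and $t$ are independent with density $a$, then $u$ has density at most $3/t_0$. Hence $\|\tilde f\|^2\geqslant\br{\cR\tilde f,\tilde f}\geqslant\|f_{t_0}\|^2-6\delta^2$. Since $\|\tilde f^\perp\|^2\leqslant2\delta^2$,
\begin{equation}\label{eq:avg}
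\|f_{t_0}\|^2\leqslant\|\Pi\tilde f\|^2+8\delta^2 .
\end{equation}

Next, in the notation of Lemma~\ref{le:test}, $\cL^*\psi=-\cR\cL\psi=\sigma^2\na^*F-\cR r$. We integrate $\partial_t\br{f_t,\psi}=\br{f_t,\cL^*\psi}$ against $a$ and use $\Pi\psi=\Pi r=0$:
\[
\sigma^2\br{\Pi\tilde f,\na^*F}=\int_0^{t_0}\Big(a(t)\br{f_t^\perp,\cR r}-a'(t)\br{f_t^\perp,\psi}\Big)\dd t\leqslant 6\delta\big(\|r\|+\eta\|\psi\|\big).
\]
As $\|\psi\|\leqslant\sigma L\|F\|_*$, this gives $[\Pi\tilde f]\leqslant 6(C_W+1)\sigma^{-1}(1+\eta L)\delta$. The function $\Pi\tilde f$ is symmetric, centered and bounded by $\|f\|_\infty$. By Theorem~\ref{th:lions} and \eqref{eq:avg}, after enlarging $K$,
\[
\|f_{t_0}\|^2\leqslant\Lambda\big(\|f\|^2-\|f_{t_0}\|^2\big)+L^{-A}\|f\|^2_\infty,\qquad\Lambda=K\sigma^{-2}(1+\eta L)^2\geqslant1 .
\]
Since $\|f_t\|_\infty\leqslant\|f\|_\infty$, iteration yields
\[
\|f_{nt_0}\|^2\leqslant\Big(\frac{\Lambda}{1+\Lambda}\Big)^n\|f\|^2+L^{-A}\|f\|_\infty^2 .
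\]
The theorem follows with $\tau=(1+\Lambda)t_0$.
\end{proof}

\begin{Rem}[Other thermostats]
Only \eqref{eq:facts}, Lemma~\ref{le:test} and invariance under relabelling were used. For Gaussian samplers, one may thus refresh each particle independently at rate $\eta$. The theorem also holds for the Langevin diffusion with friction $\eta$ and a soft potential.
\end{Rem}

\section{Large scales}\label{sec:large}

\subsection{Conventions and typical configurations}

From now on, $C$ and $c$ are positive constants that depend only on $d$, and $\rho$ is small in terms of these constants. We fix a large number $B$ and set
\[
k=\lceil B\log L\rceil,\qquad R=k^2 .
\]
The side $L$ is large in terms of $B$ and $W$. The letter $K$ stands for any bound that is $L^{o(1)}$ at fixed $B$ and $W$, and $\omega$ for any bound of the form $L^{C-cB}$. Both may change from line to line. At the end, $B$ is chosen so that $\omega\leqslant L^{-A}$. We write $x_{-i}$ for $x$ with particle $i$ deleted.

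Given $x_{-i}$, the weight $\exp(-\sum_{j\neq i}W(x_i-x_j))$ is at most $1$, with equality outside a set of volume $CN\leqslant L^d/2$. Therefore
\begin{equation}\label{eq:dom}
\text{under $\nu$, any $n$ particles have a joint density at most }(2L^{-d})^n .
\end{equation}
A set of particles is \emph{$r$-connected} if it is connected by the edges $|x_i-x_j|\leqslant r$. The maximal such sets are the \emph{$r$-clusters}. By Cayley's formula, for any measurable set $E$,
\begin{equation}\label{eq:cayley}
\text{the $10$-connected $s$-tuples that meet $E$ have volume at most }C^ss!\,|E| .
\end{equation}

\begin{Lem}\label{le:typ}
Let $\Delta=C_0\rho R^d$, with $C_0=C_0(d)$ large enough. Uniformly in $W$, the following hold outside a set of $\nu$-measure $\omega$:
\begin{enumerate}[label=(\roman*)]
\item all $10$-clusters have fewer than $k$ particles;
\item each ball of radius $10R$ contains at most $\Delta$ particles;
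\item each ball of radius $1$ contains at most $k/\log k$ particles.
\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{eq:dom} and \eqref{eq:cayley}, (i) fails with probability at most $L^d(C\rho)^k$. A set $E$ contains $n$ particles or more with probability at most $(2e\rho|E|/n)^n$. For (ii) and (iii), apply this to slightly larger balls centered at $CL^d$ grid points.
\end{proof}

We shall need a Lipschitz substitute for the partition into clusters. For $S\subset\{1,\dots,N\}$, let $\theta_S(x)$ be the length of the interval of those $r\in[2,3]$ for which $S$ is an $r$-cluster. Its endpoints are obtained from pair distances by taking minima and maxima, so that $\theta_S$ is $3$-Lipschitz. Clearly
\begin{equation}\label{eq:theta}
\sum_{S\ni i}\theta_S=1 .
\end{equation}
The sets $S\ni i$ with $\theta_S(x)>0$ are nested. They contain the $2$-cluster of $i$ and are contained in its $3$-cluster.

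Finally, we recall Dobrushin's criterion in the form proved by Wu \cite[Theorem 2.1]{Wu}. Let $\mu$ be a law on a finite product of Polish spaces. Suppose that changing coordinate $j$ changes the conditional law of coordinate $i$ by at most $c_{ij}$ in total variation, where $\max_i\sum_jc_{ij}\leqslant1/2$. Then
\begin{equation}\label{eq:dob}
\Var_\mu(\varphi)\leqslant2\sum_i\E_\mu\Var_\mu(\varphi\mid x_{-i})\qquad\text{for all }\varphi\in L^2(\mu).
\end{equation}

\subsection{The blurred measure}

Let $p(z)\propto\exp(-1/(1-|z|^2))\one_{|z|<1}$ be a probability density and $p_R=R^{-d}p(\cdot/R)$. Let $X$ have law $\nu$, and let $Y$ be obtained by adding to the $X_i$ independent noises with density $p_R$. The law $\bar\nu$ of $Y$ has a smooth density proportional to
\[
Z(y)=\int e^{-U(x)}\prod_ip_R(y_i-x_i)\,\dd x .
\]
For functions of $y$, norms and adjoints refer to $\bar\nu$. We write $i\sim j$ if $i\neq j$ and $|y_i-y_j|\leqslant3R$.

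Let $\cB$ be the open set of those $y$ that have more than $\Delta$ points in some open ball of radius $8R$. By Lemma~\ref{le:typ}(ii), its $1$-neighborhood has $\bar\nu$-measure at most $\omega$. Call $y$ \emph{sparse} if each ball of radius $7R$ contains at most $2\Delta$ of its points. Moving at most two points of some $y\notin\cB$ always gives a sparse configuration. When $y$ is sparse, the graph $\sim$ has degrees at most $2\Delta$. It then has at most $(C\Delta)^n$ subtrees with $n$ edges through a given vertex, and at most $(C\Delta)^{n-1}$ through a given edge.

\begin{Lem}\label{le:cond}
Let $y$ be sparse. Then $Z(y)>0$ and $1/2\leqslant Z(y)/Z(y_{-i})\leqslant1$. Moreover, given $Y=y$:
\begin{enumerate}[label=(\alph*)]
\item the density of $X_i$ given $X_{-i}$ is at most $2p_R(y_i-\cdot)$;
\item the law of $X$ satisfies \eqref{eq:dob};
\item property (i) of Lemma~\ref{le:typ} fails with probability at most $\omega$.
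\end{enumerate}
\end{Lem}

\begin{proof}
Suppose that $|x_j-y_j|\leqslant R$ for $j\neq i$. The function $p_R(y_i-x_i)\exp(-\sum_{j\neq i}W(x_i-x_j))$ of $x_i$ depends on $x_j$ only if $j\sim i$. Moving or deleting $x_j$ changes it by at most $CR^{-d}$ in $L^1$. Its integral therefore lies between $1-C\Delta R^{-d}\geqslant1/2$ and $1$. This gives the claims on $Z$, as well as (a) and Dobrushin's condition. For (c), a union bound over subtrees of $\sim$ gives the probability $N(C\Delta R^{-d})^{k-1}$.
\end{proof}

\begin{Lem}\label{le:poinc}
If $w$ is bounded and smooth on $\{Z>0\}$, then
\[
\Var_{\bar\nu}(w)\leqslant CL^2\|\na w\|^2+\omega\|w\|_\infty^2 .
\]
\end{Lem}

\begin{proof}
The law of the $N$ pairs $(X_i,Y_i)$ satisfies Dobrushin's condition with $c_{ij}=CL^{-d}$. Hence
\[
\Var w(Y)\leqslant2\sum_i\E\Var(w(Y)\mid X_{-i},Y_{-i})\leqslant2\sum_i\E\Var(w(Y)\mid Y_{-i}).
\]
A fiber $\{y_{-i}\text{ fixed}\}$ is either contained in $\cB$ or entirely sparse. Fibers of the first kind contribute at most $\omega\|w\|^2_\infty$. On the others $Z$ varies by a factor at most $2$, and the Poincar\'e inequality of $\T$ applies.
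\end{proof}

The next two lemmas replace convexity. The first one expresses translation invariance.

\begin{Lem}\label{le:hess}
If $y$ is sparse, then for all $F\in(\R^d)^N$,
\[
|F\cdot\na^2\log Z(y)F|\leqslant CR^{-d-2}\sum_{i\sim j}|F_i-F_j|^2 .
\]
\end{Lem}

\begin{proof}
By the Mayer expansion, $Z$ is the sum of $\prod_a\zeta_{S_a}$ over all families of disjoint sets $S_a$ of at least two labels, where
\[
\zeta_S(y)=\int\phi_S(x)\prod_{i\in S}p_R(y_i-x_i)\,\dd x_i,\qquad\phi_S=\sum_{\mathsf G}\prod_{ij\in\mathsf G}\big(e^{-W(x_i-x_j)}-1\big),
\]
and $\mathsf G$ runs over connected graphs on $S$. Since $W\geqslant0$, Penrose's tree-graph inequality \cite{Pen} bounds $|\phi_S|$ by the number of trees on $S$ whose edges all satisfy $|x_i-x_j|\leqslant1$.

Let $D$ be the derivative in the direction $F$ and $b_S=R^{-1}\max_{i,j\in S}|F_i-F_j|$. As $\zeta_S$ is translation invariant, we may subtract a common vector from the $F_i$ before differentiating it. Letting the derivatives fall on $p_R$ and integrating along each tree, we get
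\[
|D^m\zeta_S|\leqslant b_S^m\bar\zeta_S\quad(m=0,1,2),\qquad\bar\zeta_S=(CR^{-d})^{|S|-1}\,\#\{\text{spanning trees of $S$ in $\sim$}\}.
\]
The count of subtrees gives $\sum_{S\ni i}2\bar\zeta_Se^{|S|}\leqslant C\sum_{n\geqslant1}(C\rho)^n\leqslant1$ for each $i$. Under this condition, the cluster expansion theorem \cite[Theorem 5.4]{FV} states that
\[
\log Z=\sum_{n\geqslant1}\sum_{S_1,\dots,S_n}\varphi_n(S_1,\dots,S_n)\prod_{a=1}^n\zeta_{S_a},
\]
with symmetric combinatorial coefficients $\varphi_n$ such that, for each $S_1$,
\[
\sum_{n\geqslant1}n\sum_{S_2,\dots,S_n}|\varphi_n(S_1,\dots,S_n)|\prod_{a=2}^n(2\bar\zeta_{S_a})\leqslant e^{|S_1|}.
\]
This is a convergent power series in the $\zeta_S$, which we differentiate term by term. We have $|D^2\prod_a\zeta_{S_a}|\leqslant n(\sum_ab_{S_a}^2)\prod_a\bar\zeta_{S_a}$ and $n\leqslant2^{n-1}$, so that
\[
|D^2\log Z|\leqslant\sum_Se^{|S|}\bar\zeta_Sb_S^2 .
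\]
For any spanning tree of $S$, $b_S^2$ is at most $|S|R^{-2}$ times the sum of $|F_i-F_j|^2$ over its edges. The total coefficient of a given edge is thus at most
\[
R^{-2}\sum_{n\geqslant1}(C\Delta)^{n-1}(CR^{-d})^n\leqslant CR^{-d-2}.\qedhere
\]
\end{proof}

The second lemma expresses indistinguishability. A field is \emph{equivariant} if relabelling the particles relabels its components accordingly, as for the gradient of a symmetric function.

\begin{Lem}\label{le:exch}
If $F$ is Lipschitz, equivariant and vanishes on $\cB$, then
\[
\cE(F):=\int\sum_{i\sim j}|F_i-F_j|^2\dd\bar\nu\leqslant C\rho R^{d+2}\|\na F\|^2 .
\]
Consequently $\int|F\cdot(\na^2\log Z)F|\,\dd\bar\nu\leqslant\frac12\|\na F\|^2$.
\end{Lem}

\begin{proof}
Fix $i\neq j$ and all the other points. If $F$ does not vanish identically on this fiber, then the fiber is sparse and $Z$ varies on it by a factor at most $4$. Write $y_i=a+z/2$ and $y_j=a-z/2$, with $a\in\T$ and $|z|\leqslant3R$. By equivariance, $F_i-F_j$ is an odd function of $z$. The Poincar\'e inequality of the ball gives
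\[
\int_{|z|\leqslant3R}|F_i-F_j|^2\dd z\leqslant CR^2\int_{|z|\leqslant3R}\sum_{l,l'\in\{i,j\}}|\na_lF_{l'}|^2\dd z .
\]
Integrate over the other variables and sum over pairs. At each configuration, a given block $\na_lF_{l'}$ is counted at most $C\Delta$ times. The last claim follows from Lemma~\ref{le:hess}, since $\rho$ is small.
\end{proof}

\subsection{The divergence equation}

Bochner's formula will be used twice, in the following localized form.

\begin{Lem}\label{le:res}
Let $\mu$ be a symmetric law on $\T^N$ with a smooth density $e^{-V}\geqslant0$. Let $\cB'$ be a symmetric open set that contains the zeros of the density, and whose $\frac15$-neighborhood has measure at most $\omega$. Let $H=\na^*\na$ be the operator associated with the closure of the form $\int|\na\varphi|^2\dd\mu$. Let $g$ be symmetric and smooth on $\{V<\infty\}$, with $|g|\leqslant1$. For $m\in[L^{-3},1]$, set
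\[
w=(m+H)^{-1}g,\qquad\chi=\min\big(1,10\dist(\cdot,\cB')\big),\qquad F=\chi\na w .
\]
Then $F$ is Lipschitz, equivariant, vanishes on $\cB'$ and, in $L^2(\mu)$,
\[
\|\na^*F-Hw\|\leqslant\omega,\qquad\|\na F\|^2+\int F\cdot(\na^2V)F\,\dd\mu\leqslant\|Hw\|^2+\omega .
\]
\end{Lem}

\begin{proof}
The function $w$ is symmetric, and smooth on $\{V<\infty\}$ by elliptic regularity. The resolvent is Markovian, so $|w|\leqslant1/m$ and $|Hw|\leqslant2$. Let $\chi'=\min(1,(2-10\dist(\cdot,\cB'))_+)$. Testing $Hw$ against $\chi'^2w$ gives
\[
\int_{\chi<1}|\na w|^2\dd\mu\leqslant\int\chi'^2|\na w|^2\dd\mu\leqslant\int\big(2\chi'^2|wHw|+4w^2|\na\chi'|^2\big)\dd\mu\leqslant\omega .
\]
The first bound follows, because $\na^*F=\chi Hw-\na\chi\cdot\na w$. The field $F$ has compact support in $\{V<\infty\}$, and two integrations by parts give
\[
\|\na^*F\|^2=\int\big(\tr((\na F)^2)+F\cdot(\na^2V)F\big)\dd\mu .
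\]
Finally $|\na F|^2-\tr((\na F)^2)\leqslant|\na\chi|^2|\na w|^2$, since $\na^2w$ is a symmetric matrix.
\end{proof}

\begin{Pro}\label{pr:large}
If $f$ is smooth and symmetric, with $|f|\leqslant1$ and $\nu f=0$, then
\[
\|f\|^2\leqslant K[f]^2+K\,\E\Var(f(X)\mid Y)+\omega .
\]
\end{Pro}

\begin{proof}
Let $g(Y)=\E[f(X)\mid Y]$ and $b^2=\E\Var(f(X)\mid Y)$, so that $\|f\|^2=\|g\|^2+b^2$.

\medskip
\emph{A field for the blurred particles.}
Apply Lemma~\ref{le:res} to $\bar\nu$, $\cB$, $g$ and $m=L^{-3}$. The function $w$ is centered and $\|\na w\|^2\leqslant\|g\|\|w\|$. By Lemma~\ref{le:poinc},
\[
\|w\|\leqslant CL^2\|g\|+\omega,\qquad\|\na w\|^2\leqslant CL^2\|g\|^2+\omega .
\]
Moreover $Hw=g-L^{-3}w$ and $\|Hw\|\leqslant\|g\|$. Lemma~\ref{le:exch} absorbs the Hessian term, and we obtain
\begin{equation}\label{eq:slow}
\br{g,\na^*F}\geqslant\tfrac12\|g\|^2-\omega,\qquad L^{-2}\|F\|^2+\|\na F\|^2+\cE(F)\leqslant K\|g\|^2+\omega .
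\end{equation}

\medskip
\emph{A field for the true particles.}
We average $F$ over clusters. Let
\[
M_{ij}(x)=\sum_{S\ni i,j}\frac{\theta_S(x)}{|S|},\qquad\hat F(x)=M(x)\,(F*p_R^{\otimes N})(x),
\]
so that $\hat F(X)=\E[M(X)F(Y)\mid X]$. The matrix $M$ is an average of orthogonal projections and its rows sum to $1$. Rows $i$ and $j$ coincide when $|x_i-x_j|\leqslant2$. Hence $\hat F$ is admissible and the last term of $\|\hat F\|_*$ vanishes.

Let $\cC(i)$ be the $3$-cluster of $i$ and $n$ the size of the largest $3$-cluster. Almost everywhere, $|\na M_{ij}|\leqslant3n\one_{j\in\cC(i)}$. With $s_i=(\na\log p_R)(Y_i-X_i)$, define
\[
\Theta=\E\Big[n(X)^5\sum_i\sum_{j\in\cC(i)}(1+|s_i|^2)\,|F_i(Y)-F_j(Y)|^2\Big].
\]
Only sparse values of $Y$ contribute, and for these $\E[|s_i|^4\mid Y]\leqslant C$ by Lemma~\ref{le:cond}(a). If $n\leqslant k$, two particles of the same cluster satisfy $i\sim j$. On the event $n>k$ we use Lemma~\ref{le:cond}(c) and the Cauchy--Schwarz inequality, conditionally on $Y$. Thus
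\[
\Theta\leqslant K\cE(F)+\omega\|F\|^2\leqslant K\|g\|^2+\omega .
\]
Since $\sum_j\na M_{ij}=0$, the term of $\na\hat F$ in which $M$ is differentiated involves only the differences $F_j-F_i$. By Jensen's inequality,
\begin{equation}\label{eq:hatF}
\|\hat F\|_*^2\leqslant L^{-2}\|F\|^2+2\|\na F\|^2+C\Theta\leqslant K\|g\|^2+\omega .
\end{equation}

\medskip
\emph{Comparison of the two divergences.}
The field $M(x)F(y)$ gives the same velocity to any two interacting particles, so it is orthogonal to $\na U(x)$. An integration by parts gives, for smooth $\varphi(x,y)$,
\[
\E\big[MF\cdot\na_x\varphi+F\cdot\na_y\varphi\big]=\E\big[\varphi\,(\Xi-\dv F)\big],\qquad\Xi=\sum_{i,j}(F_j-F_i)\cdot(M_{ij}s_i-\na_iM_{ij}).
\]
For hard spheres, this follows by approximating $\one_\Omega$ with soft Boltzmann weights. Taking $\varphi$ to be a function of $x$ or of $y$ alone, we see that the conditional expectations of $\Xi-\dv F$ given $X$ and given $Y$ are $\na^*\hat F$ and $\na^*F$. Therefore
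\begin{equation}\label{eq:compare}
\br{f,\na^*\hat F}=\br{g,\na^*F}+\E\Cov(f(X),\Xi\mid Y).
\end{equation}

At fixed $y$, $\Xi$ is a sum over the $3$-clusters of terms that depend only on the positions in the cluster. Let $\Xi^{(l)}$ be the same sum for the configuration $x_{-l}$. It does not depend on $x_l$, and
\[
|\Xi-\Xi^{(l)}|\leqslant6n\sum_{i,j\in\cC(l)}(1+|s_i|)|F_i-F_j| .
\]
By Lemma~\ref{le:cond}(b), $\E\Var(\Xi\mid Y)\leqslant2\sum_l\E|\Xi-\Xi^{(l)}|^2\leqslant C\Theta$. Inserting this, \eqref{eq:slow} and \eqref{eq:hatF} in \eqref{eq:compare}, we get
\[
\tfrac12\|g\|^2\leqslant([f]+b)(K\|g\|+\omega)+\omega .
\]
Young's inequality concludes the proof.
\end{proof}

\section{Small scales}\label{sec:small}

It remains to bound the conditional variance. This is done in two steps.

\begin{Pro}\label{pr:high}
If $f$ is smooth and symmetric with $|f|\leqslant1$, there is a smooth $u$ with $|u|\leqslant1$ and
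\[
\|f-u\|^2+\|\na u\|^2\leqslant K[f]^2+\omega .
\]
\end{Pro}

\begin{Pro}\label{pr:local}
If $u$ is smooth and $|u|\leqslant1$, then
\[
\E\Var(u(X)\mid Y)\leqslant K\|\na u\|^2+\omega .
\]
\end{Pro}

\begin{proof}[Proof of Theorem~\ref{th:lions}]
At fixed $L$ and $N$, the seminorm $[\cdot]$ is continuous on $L^2(\nu)$. By approximation and scaling, we may assume that $f$ is smooth on $\T^N$ and that $|f|\leqslant1$. The two propositions give
\[
\E\Var(f(X)\mid Y)\leqslant2\|f-u\|^2+2\,\E\Var(u(X)\mid Y)\leqslant K[f]^2+\omega .
\]
Apply Proposition~\ref{pr:large} and take $B$ large in terms of $A$.
\end{proof}

In both cases, the proof of Proposition~\ref{pr:local} starts from Lemma~\ref{le:cond}(b), which gives
\begin{equation}\label{eq:tens}
\E\Var(u(X)\mid Y)\leqslant2\sum_i\E\big[\one_{Y\text{ sparse}}\Var(u(X)\mid Y,X_{-i})\big]+\omega .
\end{equation}

\subsection{The soft case}

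\begin{proof}[Proof of Proposition~\ref{pr:high} for soft particles]
Let $\cB'$ be the set of configurations in which some $k$ particles are $r$-connected for some $r<5$. Apply Lemma~\ref{le:res} to $\nu$, $\cB'$, $g=f$ and $m=1$. Set $u=w$ and
\[
\alpha=\br{f,Hu}=\|f-u\|^2+\|\na u\|^2 .
\]
Outside $\cB'$ a particle interacts with fewer than $k$ others. There, $\na^2U\geqslant-K$, and the last term of $\|F\|_*^2$ is at most $K\|F\|^2$. Since $\|F\|^2\leqslant\alpha$, we get
\begin{equation}\label{eq:fast}
\br{f,\na^*F}\geqslant\alpha-\omega,\qquad\|F\|^2+\|F\|_*^2\leqslant K\alpha+\omega .
\end{equation}
Hence $\alpha\leqslant K[f]^2+\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:local} for soft particles]
At the cost of $\omega$, we may assume in \eqref{eq:tens} that $X_{-i}$ has property (iii) of Lemma~\ref{le:typ}. The potential $h=\sum_{j\neq i}W(\cdot-x_j)$ then satisfies $0\leqslant h\leqslant\|W\|_\infty k/\log k$, so that $e^h\leqslant K$. By Lemma~\ref{le:cond}(a) and the Poincar\'e inequality of a ball,
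\[
\Var(u\mid y,x_{-i})\leqslant K\int_{|x_i-y_i|\leqslant R}|\na_iu|^2e^{-h(x_i)}\dd x_i .
\]
The density of $(Y,X_{-i})$ is at most $e^{-U(x_{-i})}\prod_{j\neq i}p_R(y_j-x_j)/\int e^{-U}$. Integrating against it gives $K\|\na_iu\|^2$.
\end{proof}

\subsection{Hard spheres: high frequencies}

\begin{proof}[Proof of Proposition~\ref{pr:high} for hard spheres]
We first obtain a field tangent to $\partial\Omega$ as a limit of soft models, and then make it admissible.

\medskip
\emph{A bound uniform in the stiffness.}
Let $W_n=np$, with energy $U_n$ and Gibbs measure $\nu_n$. The function $p$ is radial and decreasing, and its profile is convex near $1$. Therefore
\[
\na^2W_n(z)\geqslant-C\,\Gamma(z)\quad\text{for }|z|\geqslant\tfrac12,\qquad\text{where }\Gamma(z)=-z\cdot\na W_n(z)\geqslant0 .
\]
Add to the previous set $\cB'$ the configurations with a pair at distance less than $1/2$. For $n$ large in terms of $L$, Lemma~\ref{le:res} applies to $\nu_n$. It gives $u_n$, $\alpha_n\leqslant2$ and a field $F=F^{(n)}$ as in the soft case.

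Let $F_S=(F_i)_{i\in S}$. Let $D^S$ be the field with components $x_i-\bar x_S$ for $i\in S$ and $0$ otherwise, where $\bar x_S$ is the barycenter. Where $\theta_S>0$, the set $S$ does not interact with the other particles, so that $-D^S\cdot\na U_n=\sum_{\{i,j\}\subset S}\Gamma(x_i-x_j)$. Integrating by parts,
\begin{align*}
\int\theta_S|F_S|^2\sum_{\{i,j\}\subset S}\Gamma(x_i-x_j)\,\dd\nu_n&=-\int\dv\big(\theta_S|F_S|^2D^S\big)\dd\nu_n\\
&\leqslant k^C\int_{\theta_S>0}\big(|F_S|^2+|F_S||\na F_S|\big)\dd\nu_n .
\end{align*}
We sum over $S$, using \eqref{eq:theta} on the left. On the right, each particle is counted at most $k$ times. This gives, in $L^2(\nu_n)$,
\[
-\int F\cdot(\na^2U_n)F\,\dd\nu_n\leqslant C\int\sum_{i\neq j}\Gamma(x_i-x_j)|F_i|^2\dd\nu_n\leqslant k^C\|F\|^2+\tfrac12\|\na F\|^2 .
\]
By Lemma~\ref{le:res}, $\|F\|^2+\|\na F\|^2\leqslant k^C\alpha_n+\omega$ and $\|\na^*F\|\leqslant3$, uniformly in $n$.

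\medskip
\emph{The limit.}
The restriction of $\nu_n$ to $\Omega$ is $\nu_n(\Omega)\nu$, and $\nu_n(\Omega)\to1$. Along a subsequence, $\alpha_n\to\alpha$ and $F^{(n)}$ converges weakly in $H^1(\Omega)$ to a field $F$ that vanishes on $\cB'$. Taking $u=u_n$ for one large $n$, we have $\|f-u\|^2+\|\na u\|^2\leqslant\alpha+\omega$ in $L^2(\nu)$. For $\varphi$ smooth on $\T^N$,
\[
\Big|\int\na\varphi\cdot F\,\dd\nu\Big|=\lim_n\Big|\int\na\varphi\cdot F^{(n)}\dd\nu_n\Big|\leqslant3\|\varphi\| .
\]
So the distribution $\dv(\one_\Omega F)$ belongs to $L^2$. Near the support of $F$ the domain $\Omega$ is Lipschitz, because dilating the clusters is transversal to all the contact constraints. Hence $F$ has zero normal trace: $(x_i-x_j)\cdot(F_i-F_j)=0$ at contacts. Moreover
\[
\br{f,-\dv F}\geqslant\alpha-\omega,\qquad\|F\|_{H^1}^2:=\|F\|^2+\|\na F\|^2\leqslant k^C\alpha+\omega .
\]

\medskip
\emph{Removing the slip at contacts.}
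Let $\theta'_S=(\theta_S-\frac1{2k})_+$. Outside $\cB'$ we have $\sum_{S\ni i}\theta'_S\geqslant1/2$. Write $F=\sum_{|S|\leqslant k}F^S$, where
\[
F^S_i=\one_{i\in S}\,\frac{\theta'_S}{\sum_{S'\ni i}\theta'_{S'}}\,F_i .
\]
Then $\sum_S\|F^S\|^2_{H^1}\leqslant k^C\|F\|^2_{H^1}$. Particles in contact receive equal weights, so each $F^S$ has zero normal trace.

On the support of $F^S$, the set $S$ is at distance at least $2$ from the other particles. Near this support, $\Omega$ is thus a product in the variables $z=(x_i-\bar x_S)_{i\in S}$ and $x'=(\bar x_S,x_{S^c})$. Split $F^S$ into a common translation of the particles of $S$, which we keep, and a field $\Phi^S$ in the $z$ directions. For almost every $x'$, the extension of $\Phi^S$ by zero has its $z$-divergence in $L^2$, with norm at most $\sqrt{dk}\,\|\na_z\Phi^S\|$.

At fixed $x'$, replace $\Phi^S$ by the field $\Psi^S$ of Lemma~\ref{le:bog}, which depends on a small parameter $s_0$. This operation is linear, bounded on $L^2$ and independent of $x'$, so it commutes with derivatives in $x'$. Hence $\|\Psi^S\|_{H^1}\leqslant k^C\|F^S\|_{H^1}$. On the support of $\Psi^S$, no particle of $S$ is in contact, and $\theta_S\geqslant\frac1{2k}-16k^{-2}>0$. At each configuration, a particle is therefore moved by at most $k$ of the new fields. Their sum $F'$, translations included, satisfies $\|F'\|_{H^1}\leqslant k^C\|F\|_{H^1}$, and $\dv F'\to\dv F$ in $L^2$ as $s_0\to0$.

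Finally, $\Omega$ is Lipschitz near the supports of all these fields. Each $\Psi^S$, and each translation vector, can be approximated in $H^1(\Omega)$ by smooth functions with slightly larger support. The resulting fields are admissible. We obtain an admissible field that satisfies \eqref{eq:fast}, and so $\alpha\leqslant K[f]^2+\omega$.
\end{proof}

\subsection{Hard spheres: freeing a particle}

A hard sphere may be locked in by its neighbours, so that the conditional variances in \eqref{eq:tens} cannot be bounded one at a time. We use canonical paths \cite{JS}, along which the neighbours are taken away and then put back.

In this section, clusters are $4$-clusters. Consider a configuration whose clusters have fewer than $k$ particles, so that their convex hulls are well defined. A point is \emph{free} if it is at distance more than $4$ from all these hulls. The \emph{cage} of particle $i$ is the union of the clusters $\cC$ with $\dist(x_i,\conv\cC)\leqslant4$.

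\begin{Lem}
Let $\mathcal X$ be the set of configurations in $\Omega$ which satisfy (i) and (ii) of Lemma~\ref{le:typ}, whose cages have at most $k$ particles, and for which at least half of each ball of radius $R$ is free. Then $\nu(\mathcal X^c)\leqslant\omega$.
\end{Lem}

\begin{proof}
Let $g_s\geqslant0$ be numbers and $E_s$ be sets. Expanding the product and using \eqref{eq:dom} and \eqref{eq:cayley}, we get
\[
\E\prod_\cC\big(1+g_{|\cC|}\one_{\cC\text{ meets }E_{|\cC|}}\big)\leqslant\exp\Big(\sum_{s\geqslant1}(C\rho)^sg_s|E_s|\Big).
\]
Fix a point $a$ of a grid with mesh of order one. First take $g_s=e^s-1$ and $E_s=B(a,Cs)$. The right-hand side is bounded. Hence the probability that a particle near $a$ has more than $k$ particles in its cage is at most $Ce^{-k}$.

Next take $E_s=B(a,3R)$ and $g_s=(\exp(k^{1-d}s^d)-1)\one_{s\leqslant k}\leqslant k^{1-d}s^de^s$. The right-hand side is at most $\exp(C\rho k^{1-d}R^d)$. A cluster $\cC$ prevents a volume at most $C|\cC|^d$ from being free. By Markov's inequality, the probability that (i) holds and that a volume $|B(a,R)|/2$ of $B(a,2R)$ is not free is at most $\exp(-ck^{1-d}R^d)\leqslant e^{-k}$. A union bound over $a$ concludes.
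\end{proof}

Write $x^{j\to z}$ for $x$ with particle $j$ placed at $z$. Let $\cV(x_{-j})$ be the set of points at distance at least $2$ from $x_{-j}$. Given a unit vector $e$, a move $(x,j,z)$ with $x\in\Omega$ is called \emph{easy} if
\begin{itemize}
\item the segment $[x_j,x_j+2e]$ stays at distance more than $1$ from $x_{-j}$;
\item $x_j+2e$ and $z$ lie in a connected subset of $\cV(x_{-j})\cap B(x_j,5R)$.
\end{itemize}

\begin{Lem}\label{le:easy}
For every $e$,
\[
J_e:=\sum_j\iint\one_{\rm easy}\,|u(x)-u(x^{j\to z})|^2\,\dd z\,\nu(\dd x)\leqslant R^C\|\na u\|^2 .
\]
\end{Lem}

\begin{proof}
Fix $x_{-j}$ and view $u$ as a function on the set $O$ of allowed positions of particle $j$. Let $\bar u(a)$ be its average over $B(a,1/2)$. We compare in turn
\[
u(x_j),\quad u(x_j+2e),\quad\bar u(x_j+2e),\quad\bar u(z),\quad u(z).
\]
Integration along segments bounds the contributions of the first, second and fourth differences by $CR^d\int_O|\na u|^2$. For the third one, following the cubes of a fine grid that meet the connected set gives a path of length at most $CR^d$ within distance $1/4$ of it. Along this path, $|\na\bar u|^2\leqslant C\int_{O\cap B(x_j,6R)}|\na u|^2$. Integrating over $x_j$ and $z$ gives $R^C\int_O|\na u|^2$.
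\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:local} for hard spheres]
In \eqref{eq:tens}, bound each variance by the mean square deviation from the average of $u(X^{i\to z})$ over the points $z\in B(Y_i,R)$ that are free for $X_{-i}$. If $X\in\mathcal X$, these points fill at least half of the ball. It is thus enough to show that
\[
I=\sum_i\int_{\mathcal X}\int_{|z-x_i|\leqslant2R}\one_{z\text{ free for }x_{-i}}\,|u(x)-u(x^{i\to z})|^2\,\dd z\,\nu(\dd x)\leqslant K\|\na u\|^2 .
\]

\medskip
\emph{Choice of a direction.}
For $e$ uniform on the sphere, $|(x_j-x_l)\cdot e|\leqslant4$ has probability at most $C/|x_j-x_l|$. The $m$-th nearest neighbour of a hard sphere is at distance at least $cm^{1/d}$. The expected number of such pairs in the cage of $i$ is therefore at most $Ck^{2-1/d}$. With probability at least $1/2$, the heights $x_j\cdot e$ in the cage are distinct, and each interval of length $4$ contains at most
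\[
\ell=\lceil Ck^{1-1/(2d)}\rceil
\]
of them. Let $I_e$ be the part of $I$ where this holds. Then $I\leqslant2\sup_eI_e$, and we fix $e$.

\medskip
\emph{The paths.}
Let $j_1,\dots,j_q=i$ be the particles of the cage that are at least as high as $i$, by decreasing height. Draw parking places $z_1,\dots,z_{q-1}$ one after the other. The place $z_t$ is uniform among the points of $B(x_i,R)$ that are free for $x$ and at distance more than $4$ from $z,z_1,\dots,z_{t-1}$. Its conditional density is at most $CR^{-d}$. To go from $x$ to $x^{i\to z}$, we park $j_1,\dots,j_{q-1}$, move $i$ to $z$, and bring back $j_{q-1},\dots,j_1$.

We claim that each of these at most $2k$ moves, read backwards in the last phase, is an easy move $(x',j,z')$. The particles of the cage that are still in place are lower than $j$, and all the other particles are at distance more than $4$ from $x_j$. This gives the first condition.

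For the second, let $E(\cC)$ be the closed $2$-neighborhood of a cluster $\cC$. Call \emph{exterior} of $\cC$ the unbounded component of its complement, in a local chart. We check that $z'$ and $a=x_j+2e$ are exterior to every cluster of $x'_{-j}$. For $z'$ this follows from its choice. For $a$, there are three kinds of clusters.
\begin{itemize}
\item A displaced particle is a cluster by itself, at distance more than $2$ from $a$.
\item If $\cC$ is made of particles of the cage still in place, the ray $a+\R_+e$ misses $E(\cC)$.
\item Let $\cC'$ be a cluster of $x$ outside the cage and $\cC$ the cluster of $j$ in $x$. The set $E(\cC)$ is connected, contains $a$ and misses $E(\cC')$. If $a$ were not exterior to $\cC'$, we would have $E(\cC)\subset\conv E(\cC')$. Then $\conv\cC\subset\conv\cC'$, and $\cC'$ would belong to the cage.
\end{itemize}
For the clusters of $x'_{-j}$, the sets $E(\cC)$ are disjoint, compact and connected. As $d\geqslant2$, the boundary of each exterior is connected, by the Phragm\'en--Brouwer theorem, and it is contained in $\cV(x'_{-j})$. Follow the segment from $a$ to $z'$. Whenever it meets some $E(\cC)$, go through this boundary to its last intersection with the segment. This proves the claim.

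\medskip
\emph{Congestion.}
By the Cauchy--Schwarz inequality, $I_e\leqslant2k\,\mathcal M J_e$, where $\mathcal M$ bounds the total weight of the paths that use a given move $(x',j,z')$. To recover $(x,i,z)$ from the move, we need:
\begin{itemize}
\item the phase, the label $i$ and at most one more point, namely $z$ in the first phase and $x_i$ in the last;
\item the set $S$ of the particles parked in $x'$, and their original positions $x_S$, which also determine their order.
\end{itemize}
The change of variables only permutes coordinates and $\nu$ is uniform, so there is no Jacobian. All the labels involved belong to $B(x'_j,3R)$, which contains at most $\Delta$ particles of $x'$. The first item therefore has weight at most $CR^{2d}$. If $|S|=n$, there are at most $\Delta^n/n!$ choices for $S$, and the parking places have density at most $(CR^{-d})^n$. The second item thus has weight at most
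\begin{equation}\label{eq:weight}
\sum_{n\geqslant0}\frac{(C\rho)^n}{n!}\,\mathrm{vol}\{\text{possible values of }x_S\in\T^n\}.
\end{equation}

Let $P$ consist of $x_i$ and of the original positions of the particles of the cage whose height lies in $[x_j\cdot e-4,\,x_j\cdot e]$. It has at most $\ell+1$ points. Given the move and the first item, there are at most $(\Delta+1)^\ell$ choices for $P$. A cluster $\cC$ of $x_S$ is either a whole cluster of the cage, or is within distance $4$ of a point of $P$. In both cases it meets the $4|\cC|$-neighborhood of $P$. Decomposing $x_S$ into clusters and using \eqref{eq:cayley}, we bound \eqref{eq:weight} by
\[
(\Delta+1)^\ell\exp\Big((\ell+1)\sum_{s\geqslant1}(C\rho)^ss^d\Big)\leqslant e^{C\ell\log R}.
\]
Since $\ell\log R=o(\log L)$, we get $\mathcal M\leqslant K$. Lemma~\ref{le:easy} concludes the proof.
\end{proof}

\section{Supplementary material}\label{sec:supp}

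\subsection{A divergence lemma with polynomial constants}

The construction below is that of Bogovski\u\i{} \cite{Bog}, and the use of the Fourier transform follows Dur\'an \cite{Dur}. We stop the dilation after a short time, which keeps the constants polynomial in the dimension.

\begin{Lem}\label{le:bog}
Let $2\leqslant|S|\leqslant k$, $E=\{z\in(\R^d)^S:\sum_iz_i=0\}$ and $0<s_0<k^{-3}$. Consider the fields $\Phi\in L^2(E;E)$ supported where $|z_i|\leqslant3k$ and $|z_i-z_j|\geqslant1$ for all $i\neq j$. On these fields there is a linear map $\Phi\mapsto\Psi$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item On the support of $\Psi$, all pair distances are at least $1+s_0/2$. Each point of this support is obtained from a point of the support of $\Phi$ by moving each particle by at most $4k^{-2}$.
\item $\|\Psi\|\leqslant k^C\|\Phi\|$.
\item If $g=\dv\Phi\in L^2(E)$, then $\|\na\Psi\|\leqslant k^C(\|\Phi\|+\|g\|)$, and $\dv\Psi\to g$ in $L^2$ as $s_0\to0$.
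\end{enumerate}
\end{Lem}

\begin{proof}
Let $a$ be a random point of $E$ with $|a|\leqslant1/4$, whose density $q$ is a product of smooth one-dimensional bumps of width $c/\sqrt k$. The Fourier transforms of $q$ and $aq$ are bounded by $k^C(1+|\kappa|)^{-2}$. Let $t=k^{-3}$ and $h_s(z)=z+s(z+a)$. Denoting by $\#$ the push-forward of vector-valued distributions, set
\[
\Psi=(1+t)\,\E\big[(h_t)_\#\Phi\big]+\int_{s_0}^t\E\big[(h_s)_\#\big((z+a)g\big)\big]\dd s=:\Psi_1+\Psi_2,
\]
where $g=\dv\Phi$. Property (a) follows from the form of $h_s$. For a test function $\varphi$,
\[
\int\Psi\cdot\na\varphi=\E\int\Phi\cdot\na(\varphi\circ h_t)+\E\int g\,(\varphi\circ h_t-\varphi\circ h_{s_0})=-\E\int g\;\varphi\circ h_{s_0}.
\]
Hence $\dv\Psi=\E[(h_{s_0})_\#g]$, which converges to $g$ if $g\in L^2$.

We have $\hat\Psi_1(\kappa)=(1+t)\hat q(t\kappa)\hat\Phi((1+t)\kappa)$, so that $\|\Psi_1\|_{H^1}\leqslant k^C\|\Phi\|$. Let
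\[
\beta_s(\kappa)=\frac{1+|\kappa|}{(1+s|\kappa|)^2},\qquad Q\varphi(\kappa)=\int_0^1\beta_s(\kappa)\varphi((1+s)\kappa)\,\dd s .
\]
Then $\int_0^1\beta_s\,\dd s=1$ and $\beta_s(\kappa/(1+s))\leqslant4\beta_s(\kappa)$. Jensen's inequality and a change of variables show that $Q$ has norm at most $2$ on $L^2$. With $\varphi=|\hat g|+|\widehat{zg}|$,
\[
(1+|\kappa|)|\hat\Psi_2|\leqslant k^CQ\varphi,\qquad|\hat\Psi_2|\leqslant k^CQ\Big(\frac{\varphi}{1+|\kappa|}\Big).
\]
The first bound gives (c). The second gives (b), because $g=\dv\Phi$ and $zg=\dv(z\otimes\Phi)-\Phi$.
\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of Proposition~\ref{pr:lower}]
By translation invariance, $\nu\phi=0$. Let $\phi_i=\cos(2\pi x_i^1/L)$ and $D_i=\phi_i-\E[\phi_i\mid x_{-i}]$. The conditional law of $x_i$ is within $C\rho$ of the uniform law in total variation, so that $\br{\phi,D_i}=\|D_i\|^2\geqslant1/4$. For $j\neq i$, the oscillation of $D_j$ in $x_i$ is at most $CL^{-d}$, whence $|\br{D_i,D_j}|\leqslant CL^{-d}$. Thus $\|\sum_iD_i\|^2\leqslant CN$, and the Cauchy--Schwarz inequality gives $\|\phi\|^2\geqslant cN$. In particular,
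\[
\|v\cdot\na\phi\|\leqslant C\sigma\|\phi\|/L .
\]

For (a), we have $\partial_t\br{\phi,P_t\phi}=-\br{v\cdot\na\phi,(P_t\phi)^\perp}$. By \eqref{eq:facts},
\[
\|\phi\|^2-\br{\phi,P_t\phi}\leqslant\frac{C\sigma}{L}\sqrt{\frac t\eta}\;\|\phi\|^2 .
\]
For (b), stationarity gives $\E|\phi(X_t)-\phi(X_0)|^2\leqslant t^2\|v\cdot\na\phi\|^2\leqslant Ct^2L^{-2}\|\phi\|^2$.

For (c), let $P$ be the transition operator. One step changes $\phi$ by at most $2\pi/L$, and $1-\lambda^n\leqslant n(1-\lambda)$ on $[-1,1]$. By the spectral theorem,
\[
\br{\phi,(I-P^n)\phi}\leqslant n\br{\phi,(I-P)\phi}\leqslant\frac{Cn}{L^2}\leqslant\frac{Cn}{NL^2}\|\phi\|^2 .\qedhere
\]
\end{proof}

\end{document}
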